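\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\ul}{\underline\lambda}

\begin{document}
\title[Critical exponents between two and three]{Renormalization of unimodal maps with critical exponent between two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove global universality of period doubling for every real critical exponent $2\le r\le 3$, and in particular for the cubic fold $|x|^3$. The doubling operator has a unique fixed point, which attracts every infinitely renormalizable $C^3$ map exponentially fast. Consequently, the Cantor attractors of any two such maps are $C^{1+\alpha}$ conjugate. The proof rests on a convexity theorem for limits of renormalization.
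\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ya}, convergence of renormalization for circle maps with cubic critical points is derived from complex \emph{a priori} bounds and quasiconformal rigidity. This route requires the critical point to be holomorphic. It is already unavailable for the cubic fold $|x|^3$, although universality is expected for every critical exponent $r>1$.

This paper establishes the universality of period doubling, discovered in \cite{Fei,CT}, for all real $r\in[2,3]$. The main result, Theorem~\ref{main1}, says that the doubling operator has one fixed point, and that every infinitely renormalizable map converges to it exponentially. Rigidity of the attractors follows (Theorem~\ref{main2}).

For even integers $r$ these statements belong to the theory of Sullivan, McMullen and Lyubich \cite{Su,McM,Ly}, which followed Lanford's local theorem for $r=2$ \cite{La}. Fixed points exist for all $r>1$ by the work of Epstein \cite{Ep} and Martens \cite{Ma}. To our knowledge, the published convergence results for other exponents are perturbative. They treat $r$ close to $1$ \cite{CEL}, or in an unspecified neighborhood of an even integer \cite{CS,GY1}; see \cite{GY2} for circle maps.

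Following Epstein, we work with the inverse of the diffeomorphic part of the map, and regard the scaling factors as unknowns. Separating the scalings from the nonlinearity is also the strategy of \cite{Ma}. There are two new steps. Theorem~\ref{convex} shows that in every limit of renormalization this inverse is convex, which confines it to a small explicit class. Theorem~\ref{contr} is a contraction estimate in that class. Both use numerical inequalities between elementary expressions, which can be checked with a calculator.

We do not prove the conjecture in full. Only period doubling is treated, and our estimates have little room to spare at $r=3$.

\section{Preliminaries}

\subsection{Unimodal maps and period doubling}
A \emph{unimodal map of exponent $r$} is a map
$$f(x)=F(|x|^r),\qquad x\in[-1,1],$$
where $F$ is a decreasing $C^3$ diffeomorphism defined near $[0,1]$, with $F(0)=1$ and $F(1)>-1$. Its \emph{scaling factor} is $\lam=-f(1)$. The map is \emph{renormalizable} if $0<\lam<f(\lam)$ and $|f^2(\lam)|<\lam$. In this case
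$$\cR f(x)=-\lam^{-1}f^2(\lam x)$$
is again unimodal of exponent $r$. If all $\cR^nf$ are defined, then $f$ is \emph{infinitely renormalizable}, and the closure of its critical orbit is called its \emph{attractor}.

For such a map put
$$U=F^{-1}:[-\lam,1]\to[0,1],\qquad u=U^{1/r}.$$
Thus $U(1)=0$, $U(-\lam)=1$, and $u$ is the positive inverse branch of $f$. Let $\cR U$ and $\lam'$ be the corresponding data of $\cR f$. Then
\begin{equation}\label{ren}
\cR U(x)=\lam^{-r}U(u(-\lam x)),
\end{equation}
and the point $b=f(\lam)>\lam$ satisfies
\begin{equation}\label{scal}
b^r=U(\lam\lam'),\qquad \lam^r=U(b).
\end{equation}
Along an orbit $f_n$ of $\cR$ we write $F_n,U_n,\lam_n$, and so on.

\subsection{Real \emph{a priori} bounds and the Epstein class}
For an open interval $I$, let $\mathbb C_I=(\mathbb C\setminus\mathbb R)\cup I$. Let $\cP(I)$ be the class of holomorphic functions on $\mathbb C_I$ which are real on $I$ and map the upper half-plane into the lower one.

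\begin{defn}
An \emph{Epstein orbit} is a sequence $(f_n)_{n\in\mathbb Z}$ with $f_{n+1}=\cR f_n$, such that the $\lam_n$ lie in a compact subset of $(0,1)$, and $U_n\in\cP((-\lam_n-a,1+a))$ for some $a>0$ independent of $n$.
\end{defn}

We use Sullivan's real bounds in the following form; see \cite{Su} and \cite[\S VI.2]{dMvS}. They do not depend on $r$ being an even integer; compare \cite{Ma} and \cite[\S2.1]{LS}.

\begin{thm}\label{real}
Let $f$ be infinitely renormalizable, and $f_n=\cR^nf$. Every sequence $n_k\to\infty$ has a subsequence along which $F_{n_k+n}$ converges in $C^1[0,1]$ for each $n\in\mathbb Z$. The limits form an Epstein orbit.
\end{thm}

\begin{lem}\label{ext}
In an Epstein orbit, $U_n\in\cP(J_n)$, where $J_n=\big(-\lam_{n-1}^{-1},(\lam_{n-1}\lam_{n-2})^{-1}\big)$.
\end{lem}
\begin{proof}
By \eqref{ren}, $U_n\in\cP((-\lam_{n-1}^{-1},1))$, and $0<U_n<\lam_{n-1}^{-r}$ on this interval. Hence $\psi_n(x)=u_n(-\lam_nx)$ is holomorphic on $\mathbb C_{J_{n+1}}$, preserves both half-planes, and maps $J_{n+1}$ into $(0,\lam_{n-1}^{-1})\subset J_n$.

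Fix $n$. The maps $\Psi_m=\psi_m\circ\dots\circ\psi_{n-1}$, $m<n$, form a normal family on $\mathbb C_{J_n}$, and
$$U_m\circ\Psi_m=(\lam_m\cdots\lam_{n-1})^r\,U_n\quad\text{on }[-\lam_n,1].$$
By the Koebe theorem the $U_m$ have uniformly bounded distortion on $[-\lam_m,1]$. So $\Psi_m\to1$ as $m\to-\infty$, first on $[-\lam_n,1]$ and then locally uniformly on $J_n$. The displayed identity now extends $U_n$ across any compact subinterval of $J_n$.
\end{proof}

\subsection{Renormalization theorems}

\begin{thm}\label{main1}
Let $2\le r\le3$. There is a unimodal map $f_*(x)=F_*(|x|^r)$, with $F_*$ real-analytic, such that:
\begin{enumerate}
\item $f_*$ is the only fixed point of $\cR$ of exponent $r$;
\item every Epstein orbit of exponent $r$ is constant and equal to $f_*$;
\item for every infinitely renormalizable $f$ of exponent $r$ there is $C$ such that
$$\|F_n-F_*\|_{C^3[0,1]}\le C\gamma^n,\qquad \gamma=0.996.$$
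\end{enumerate}
\end{thm}

The value of $\gamma$ is far from optimal. In particular, the scaling factors $\lam_n$ converge to a limit which depends only on $r$.

\begin{thm}\label{main2}
There is $\alpha>0$ with the following property. If two infinitely renormalizable maps have the same exponent $r\in[2,3]$, then the conjugacy between their attractors which matches the critical points extends to a $C^{1+\alpha}$ diffeomorphism of $\mathbb R$.
\end{thm}

\section{\emph{A priori} bounds for the nonlinearity}

From now on $2\le r\le3$, and we put $\theta=1-1/r$ and $c=(1-r^{-2})/2$.

\subsection{Logarithmic derivatives}
Associate with $U$ the functions
$$N=\frac{U''}{U'},\quad S=N'-\frac{N^2}2,\quad g=-\frac{U'}U>0,\quad G=\frac1{1-x}-g,\quad E=2G-N.$$
Here $G$ is the logarithmic derivative of $U/(1-x)$, and $G(1)=N(1)/2$. Differentiation gives
\begin{equation}\label{ode}
g'=g(g+N),\qquad G'=G^2+gE,\qquad \big((1-x)^2E\big)'=-(1-x)^2\big(S+\tfrac12E^2\big).
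\end{equation}
Since $u'=-ug/r$, the chain rule turns \eqref{ren} into
\begin{align}
N_{\cR U}(x)&=-\lam P(-\lam x),\qquad P=N+\theta g-\frac{ug}r\,N(u),\label{recN}\\
S_{\cR U}(x)&=\lam^2\Big[S+g^2\Big(c+\frac{u^2S(u)}{r^2}\Big)\Big](-\lam x).\label{recS}
\end{align}

In the rest of this section we fix an Epstein orbit and set
$$\Lam_*=\sup_n\lam_n,\qquad \Gamma=\max\{0,\ \sup_nG_n(1)\}.$$
Statements without an index hold for every member of the orbit.

\begin{lem}\label{pick}
Let $\Lam_*\le\Lam<1$. On $[-\Lam,1]$ we have $S\ge0$, the functions $N$ and $G$ are nondecreasing, and
$$N\le2G\le2\Gamma,\qquad -\frac{\Lam}{1+\Lam x}\le G(x)\le\frac{\Lam^2}{1-\Lam^2x}.$$
The function $N$ and each of its derivatives are bounded there, uniformly along the orbit.
\end{lem}
\begin{proof}
By Lemma~\ref{ext} and the Herglotz representation,
$$U(x)=(1-x)\int\frac{dm(s)}{1-sx}$$
for a positive measure $m$ on $[-\Lam,\Lam^2]$. Let $\langle\cdot\rangle$ be the average with respect to $dm(s)/(1-sx)$, and let $a=s/(1-sx)$. Then $G=\langle a\rangle$ and $G'=2\langle a^2\rangle-\langle a\rangle^2\ge G^2$. This gives the assertions about $G$, and $E\ge0$ by \eqref{ode}. Functions of class $\cP$ have $S\ge0$, so $N'\ge0$. The uniform bounds follow from the Koebe theorem.
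\end{proof}

\subsection{Bounds for the scaling factors}
Put $m_\rho=\max_{[0,1]}b^\rho(1-b)=\rho^\rho/(\rho+1)^{\rho+1}$. Thus $m_3=27/256<0.10547$.

\begin{lem}\label{lambda}
We have $\Lam_*<0.577$, and $\Lam_*<1/2$ if $r\le2.2$. Moreover, let $r\le\rho\le3$, and suppose that $G_n\le\bar G$ on $[0,1]$ for all $n$, where $0\le\bar G\le1$. Then
\begin{equation}\label{I}
\Lam_*^\rho(1-\Lam_*^2)\le m_\rho\exp\int_{\Lam_*^2}^{4/5}\bar G .
\end{equation}
\end{lem}
\begin{proof}
Write $\Lam=\Lam_*$. By \eqref{scal} and $\lam<b$,
\begin{equation}\label{I0}
\Big(\frac\lam b\Big)^\rho\le\Big(\frac\lam b\Big)^r=\frac{1-b}{1-\lam\lam'}\exp\int_{\lam\lam'}^bG\le\frac{1-b}{1-\Lam^2}\exp\int_{\Lam^2}^b\bar G
\end{equation}
for any majorant $\bar G\le1/(1-x)$ of $G$. If $0\le\bar G\le1$, then $b^\rho(1-b)\exp\int^b\bar G$ decreases for $b\ge4/5$. This proves \eqref{I}.

Now use \eqref{I0} with $\rho=3$ and $\bar G=\Lam^2/(1-\Lam^2x)$. Letting $\lam$ tend to $\Lam$, we find $b\in[\Lam,1]$ with
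$$\Lam^3(1-\Lam^2)\le(1+\Lam^2)\,b^3(1-b).$$
If $\Lam\ge3/4$, then $b^3(1-b)\le\Lam^3(1-\Lam)$, which gives the false inequality $1+\Lam\le1+\Lam^2$. The function $\Lam^3(1-\Lam^2)/(1+\Lam^2)$ is log-concave and exceeds $m_3$ at $0.62$ and at $0.75$. Hence $\Lam<0.62$.

Therefore $\bar G\le1$, and \eqref{I} reads
$$\Lam^\rho\,\frac{1-0.8\Lam^2}{1+\Lam^2}\le m_\rho.$$
For $\rho\ge2.2$ the left side increases on $[0,0.62]$. At $(\rho,\Lam)=(3,0.577)$ it exceeds $0.1057>m_3$. At $(2.2,0.5)$ it exceeds $0.139>m_{2.2}$.
\end{proof}

\subsection{Convexity}
Let $L=1/2$ if $r\le2.2$, and $L=0.577$ otherwise. Then $\Lam_*<L\le(r-1)/2$.

\begin{lem}\label{lowN}
Let $\Lam_*\le\Lam\le L$. Then on $[-\Lam,1]$,
\begin{equation}\label{lowNeq}
N(x)\ge-\Lam\Big(\frac\theta{1+\Lam x}+(2-\theta)\Gamma\Big).
\end{equation}
Furthermore,
\begin{equation}\label{II}
\Gamma\le\frac{\theta\Lam\max\{0,2\Lam-1\}}{2(1-\Lam)(1-\Lam^2)},
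\end{equation}
and $N(1)<0$ if $\Lam<1/2$.
\end{lem}
\begin{proof}
By \eqref{recN}, the bound \eqref{lowNeq} follows from
\begin{equation}\label{Pup}
P(x)\le\frac\theta{1-x}+(2-\theta)\Gamma,\qquad x\in[-\lam,\lam\Lam].
\end{equation}
For such $x$ we have $x<\lam=u(b)<u(x)\le1$, so $N(u(x))\ge N(x)$. Put $a=ug/r$. If $a\le1$, then
$$P\le(1-a)N+\theta g\le\frac\theta{1-x}+(2-\theta-2a)G.$$
If $G(x)\ge0$, then $g\le1/(1-L^2)<r$, so $a\le1$ and \eqref{Pup} holds.

Suppose $G(x)<0$. It suffices to show that $ug\le1+L$, since then $a\le(r+1)/(2r)=1-\theta/2$. For $x\le0$, Lemma~\ref{pick} gives $g\le1/(1-x)+L/(1+Lx)\le1+L$. For $x>0$ we have $\lam\ge x/L$, and $U(x)\le(1-x)/(1+\lam)$ because $G<0$ on $[-\lam,x]$. Hence
$$ug\le\Big(\frac{1-x}{1+x/L}\Big)^{1/3}\Big(\frac1{1-x}+L\Big).$$
The right side is log-convex on $[0,L^2]$ and equals $1+L$ at $0$. At $L^2$ it is less than $1.46$ for $L=1/2$, and less than $1.56$ for $L=0.577$. This proves \eqref{lowNeq}.

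Since $u(-\lam)=1$, we have
\begin{equation}\label{end}
N_{\cR U}(1)=-\lam P(-\lam),\qquad P(-\lam)\ge N(-\lam)+(\theta-2\Gamma/r)\,g(-\lam).
\end{equation}
Here $\Gamma<1/2$ by Lemma~\ref{pick}, so $\theta-2\Gamma/r\ge0$. Insert \eqref{lowNeq} and $g(-\lam)\ge1/(1+\Lam)-\Gamma$:
$$-P(-\lam)\le\theta\,\frac{2\Lam-1}{1-\Lam^2}+\Gamma\Big(\Lam(2-\theta)+\theta+\frac2{r(1+\Lam)}\Big).$$
The coefficient of $\Gamma$ is largest at $r=2$, $\Lam=0.577$, where it is less than $2$. Taking the supremum along the orbit gives \eqref{II}. If $\Lam<1/2$, then $\Gamma=0$ and $P(-\lam)>0$.
\end{proof}

\begin{thm}[Convexity]\label{convex}
In an Epstein orbit of exponent $r\in[2,3]$, we have $N<0$ and $0\le S\le1/2$ on $[-\min\{L,0.533\},1]$. In particular $\Gamma=0$.
\end{thm}
\begin{proof}
If $r\le2.2$, then $\Lam_*<1/2$ and $\Gamma=0$. Otherwise apply \eqref{II} and \eqref{I} alternately, with $\theta\le2/3$, $\rho=3$ and constant $\bar G$:
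$$\Lam_*<0.577\ \Rightarrow\ \Gamma\le0.105\ \Rightarrow\ \Lam_*<0.54\ \Rightarrow\ \Gamma\le0.045\ \Rightarrow\ \Lam_*<0.533\ \Rightarrow\ \Gamma\le0.036.$$
(The two sides of \eqref{I} are $0.1115\ldots$ and $0.1112\ldots$ at $0.54$, and they are $0.1084\ldots$ and $0.1079\ldots$ at $0.533$.)

Take $\Lam=\min\{L,0.533\}$. By \eqref{lowNeq} and $G\ge N/2$, we have $g\le1.57$ on $[-\Lam,\Lam^2]$. Let $M$ be the supremum of the $S_n$ on $[-\Lam,1]$. By \eqref{recS},
$$M\le\Lam^2\big(M+1.57^2(c+M/r^2)\big).$$
The right side has slope less than $1$ in $M$. At $M=1/2$, where $c+M/r^2=1/2$, it is less than $1/2$. So $M\le1/2$.

It remains to prove $N(1)<0$. If $r\le2.6$, then \eqref{I} with $\rho=2.6$ and $\bar G=0.036$ gives $\Lam_*<1/2$, and Lemma~\ref{lowN} applies.

Let $r\ge2.6$, so that $\theta\ge8/13$ and $\Lam=0.533$. We claim that $E<0.175(1-x)$ on $[-\Lam,1)$. By \eqref{ode} this holds near $1$. At the first point where it fails, \eqref{ode} would give
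$$E(x)\le(1-x)\Big(\frac16+\frac{0.175^2(1-x)^2}{10}\Big)<0.174(1-x),$$
which is absurd. Thus $E\le0.27$, and
$$g(-\lam)=\frac1{1+\lam}-\frac{(N+E)(-\lam)}2\ge0.517-\frac{N(-\lam)}2.$$
Also $N(-\lam)\ge-0.745\,\theta-0.74\,\Gamma$ by \eqref{lowNeq}. Substitution in \eqref{end} yields
$$-P(-\lam)\le\theta\big(0.745(1-\theta/2)-0.517\big)+2\Gamma\le-0.001\,\theta+2\Gamma.$$
Hence $2\Gamma\le2\Lam\Gamma$. So $\Gamma=0$, and $P(-\lam)>0$.
\end{proof}

\subsection{Explicit bounds}
We divide $[2,3]$ into the five intervals $[r_1,r_2]$ of Table~\ref{t1}. From now on $r\in[r_1,r_2]$, and $\Lam,\ul,T_0,T_1$ are the constants in the corresponding column. Put
$$\bar\theta=1-\frac1{r_2},\qquad\omega(x)=\frac{\bar\theta\Lam}{1+\Lam x},\qquad \hat g(x)=\frac1{1-x}+\frac{\omega(x)}2,$$
and let $g_-,g_0,g_+$ be the values of $\hat g$ at $-\Lam,0,\Lam^2$. The functions $\hat g$ and $(1-x)\hat g^2$ are convex on $[-\Lam,\Lam^2]$ and increasing on $[0,\Lam^2]$.

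\begin{table}[ht]
\caption{Chosen constants, and derived quantities rounded up.}\label{t1}
\begin{tabular}{c|ccccc}
$[r_1,r_2]$&$[2,2.2]$&$[2.2,2.4]$&$[2.4,2.6]$&$[2.6,2.8]$&$[2.8,3]$\\\hline
$\Lam$&0.45&0.475&0.495&0.51&0.53\\
$\ul$&0.34&0.36&0.385&0.405&0.425\\
$T_0$&0.34&0.40&0.45&0.50&0.56\\
$T_1$&0.56&0.69&0.81&0.92&1.09\\\hline
$g_-$&0.8436&0.8569&0.8707&0.8839&0.8993\\
$g_0$&1.1228&1.1386&1.1524&1.1640&1.1767\\
$g_+$&1.3664&1.4165&1.4604&1.4963&1.5445\\
$m_{r_2}$&0.1371&0.1275&0.1192&0.1120&0.1055\\
$\tilde T_0$&0.335&0.394&0.447&0.493&0.557\\
$\tilde T_1$&0.552&0.681&0.804&0.914&1.081
\end{tabular}
\end{table}

\begin{prop}\label{class}
In an Epstein orbit, $\ul<\lam_n<\Lam$ for all $n$. On $[-\Lam,1]$,
$$-\omega<N<0,\qquad -\omega/2<G\le0,\qquad 0\le S\le1/2.$$
\end{prop}
\begin{proof}
In each column $\Lam^{r_2}(1-\Lam^2)>m_{r_2}$. So \eqref{I} with $\bar G=0$ gives $\Lam_*<\Lam$. The bounds on $N,G,S$ follow from Theorem~\ref{convex}, \eqref{lowNeq} and $N\le 2G$.

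Let $t=\inf\lam_n>0$. Since $G\le0$, we have $b^r\le(1-\lam\lam')/(1+\lam)\le1-t$, and so $1-b\ge(t/r)(1+t/4)$. Moreover,
$$\lam^r=\frac{1-b}{1+\lam}\exp\int_{-\lam}^bG\ge\frac{1-b}{1+\lam}(1-\Lam)^{\bar\theta/2}.$$
Therefore
$$r\,t^{r-1}\,\frac{1+t}{1+t/4}\ge(1-\Lam)^{\bar\theta/2}.$$
For $t\le0.53$ the left side increases in $t$ and decreases in $r$. At $(r_1,\ul)$ it is at most $0.840$, $0.806$, $0.797$, $0.782$, $0.774$ in the five columns. The right side is at least $0.849$, $0.828$, $0.810$, $0.795$, $0.777$. Hence $t>\ul$.
\end{proof}

\section{The contraction estimate}

For $a_1\ge a_0>0$, let $\cB(a_0,a_1)$ be the continuous function which equals $a_0$ on $[0,1]$, is affine on $[-\Lam,0]$, and equals $a_1$ at $-\Lam$. We use the following observation twice.

\smallskip
$(*)$ \emph{Let $q\ge0$ be convex on $[-\Lam,0]$, and convex and increasing on $[0,\Lam^2]$. For $0<t\le\Lam$, the function $t^2(\cB(a_0,a_1)+q)(-tx)$ is at most
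$$\tilde a_0=\Lam^2\max\{a_0+q(0),\ a_1+q(-\Lam)\}$$
on $[0,1]$. On $[-\Lam,0]$ it lies below the affine function with values $\tilde a_0$ at $0$ and $\tilde a_1=\Lam^2(a_0+q(\Lam^2))$ at $-\Lam$.}

\subsection{Dependence on the scaling factor}
Let $V$ be one of the functions $U_n$ of an Epstein orbit, with scaling factor $\mu$. In this subsection $N,S,g$ refer to $V$. For $t\in[\ul,\Lam]$ put $v_t=(V/V(-t))^{1/r}$. Let $N^t$ and $S^t$ be the right sides of \eqref{recN} and \eqref{recS}, with $(U,u,\lam)$ replaced by $(V,v_t,t)$. They are defined on $[-\Lam,1]$, and $N^\mu=N_{\cR V}$, $S^\mu=S_{\cR V}$.

Put $T=2S+xS'$ and $\xi(y)=yN(y)$. By Proposition~\ref{class}, for $y\in[0,1]$,
\begin{equation}\label{xi}
|y\xi'(y)|\le0.6,\qquad \theta\le\theta-\xi(y)/r\le3/4.
\end{equation}

\begin{lem}\label{source}
On $[-\Lam,1]$, both $|T|$ and $|t\,\partial_tS^t|$ are at most $\cB(T_0,T_1)$. Moreover,
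$$|t\,\partial_tN^t(0)|\le\Lam\big(\bar\theta+0.6\,\Lam g_0g_-/r_1^2\big).$$
\end{lem}
\begin{proof}
Write $y=-tx$, $v=v_t(y)$ and $\hat c=c+v^2S(v)/r^2\in[0,1/2]$. Differentiation gives
\begin{equation}\label{dS}
t\,\partial_tS^t(x)=t^2\Big[T+2\hat c\,g\,(g+yg')-\frac{g^2}{r^3}\,v^2T(v)\big(yg+tg(-t)\big)\Big],
\end{equation}
where functions without an argument are evaluated at $y$. The same expression, with $t=\mu$ and without the term $tg(-t)$, equals $T_{\cR V}(x)$.

On $[-\Lam,\Lam^2]$ we have $0\le g+N\le1/(1-x)$ and $0\le g'\le(1-x)^{-2}$. By \eqref{ode}, it follows that
$$0\le g+yg'\le\hat g+y_+(1-y)^{-2},\qquad y_+=\max\{y,0\}.$$
Both $|yg|$ and $|yg+tg(-t)|$ are at most $\Lam^2g_++\Lam g_-<1$.

Suppose $|T|\le C\cB(T_0,T_1)$ with $C\ge1$. Apply $(*)$ to $(T_0,T_1)$ and
$$q(y)=\hat g^2\,(1+T_0/r_1^3)+y_+\hat g\,(1-y)^{-2}.$$
It shows that $|T_{\cR V}|$ and $|t\,\partial_tS^t|$ are at most $C\cB(\tilde T_0,\tilde T_1)$, where $\tilde T_i<T_i$ are listed in Table~\ref{t1}. The supremum of $|T|/\cB(T_0,T_1)$ along the orbit is finite, so it must be less than $1$. The first assertion follows on taking $C=1$.

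At $x=0$ we get
$$t\,\partial_tN^t(0)=-t\Big[P(0)+\frac{g(0)}{r^2}\,v\xi'(v)\,tg(-t)\Big],$$
where $P$ is formed with $v_t$. Here $P(0)\ge\theta-\omega(0)>0$. Since $vg(0)/r\le1-\theta/2$, the argument for \eqref{Pup} gives $P(0)\le\theta$. Now use \eqref{xi}.
\end{proof}

\subsection{Statement}
Call an infinitely renormalizable map, or its function $U$, \emph{admissible} if $\lam,\lam'\in[\ul,\Lam]$, and if $-\omega\le N\le0$ and $G\ge-\omega/2$ on $[-\lam,1]$. Then $1/(1-x)\le g\le\hat g$.

Let $V$ be as above, with consecutive scaling factors $\mu,\mu'$. With $\nu,\sigma_0,\sigma_1$ from Table~\ref{t2}, define
$$d(U,V)=\max\Big\{\frac{|N_U(0)-N_V(0)|}\nu,\ \sup_{[-\lam,1]}\frac{|S_U-S_V|}{\cB(\sigma_0,\sigma_1)}\Big\},\quad \ell=\Big|\log\frac\lam\mu\Big|,\quad\ell'=\Big|\log\frac{\lam'}{\mu'}\Big|.$$

\begin{thm}\label{contr}
If $U$ is admissible and $V$ belongs to an Epstein orbit of the same exponent, then
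$$d(\cR U,\cR V)\le\gamma\max\{d(U,V),\ell\},\qquad \ell\le\gamma\max\{d(U,V),\ell'\}.$$
\end{thm}

Thus the shape of the map is contracted forward in time, and the scaling factor is contracted backward in time. The proof occupies the rest of the section. It uses the constants
\begin{gather*}
k=(1-\Lam^2)^{-\bar\theta},\qquad p=\tfrac12(1+\Lam)g_-,\qquad B=\tfrac13(1+2\Lam^2)\sigma_0,\qquad A=k\nu+B,\\
Z=\sigma_0/r_1^2+T_0\Lam(1+\Lam)pA/r_1^3,\qquad \bar b=(1-\ul)^{1/r_2},\\
L_1=\bar b-\ul^2,\qquad L_2=1+\tfrac12\ul(1-\ul)-\tfrac{10}9\ul(1+\ul).
\end{gather*}

\begin{table}[ht]
\caption{Chosen constants, and derived quantities rounded up.}\label{t2}
\begin{tabular}{c|ccccc}
$[r_1,r_2]$&$[2,2.2]$&$[2.2,2.4]$&$[2.4,2.6]$&$[2.6,2.8]$&$[2.8,3]$\\\hline
$\nu$&0.70&0.84&0.98&1.12&1.34\\
$\sigma_0$&0.70&0.90&1.13&1.36&1.75\\
$\sigma_1$&0.98&1.27&1.56&1.87&2.40\\\hline
$k$&1.132&1.161&1.189&1.214&1.246\\
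$p$&0.612&0.632&0.651&0.668&0.688\\
$B$&0.328&0.436&0.562&0.690&0.912\\
$A$&1.120&1.411&1.727&2.049&2.581\\
$Z$&0.194&0.210&0.224&0.232&0.260\\
$L_1$&0.713&0.701&0.682&0.667&0.651\\
$L_2$&0.606&0.572&0.526&0.489&0.450\\\hline
$\tilde\sigma_0$&0.684&0.894&1.114&1.348&1.742\\
$\tilde\sigma_1$&0.944&1.236&1.545&1.850&2.378\\
$\tilde\nu$&0.687&0.828&0.971&1.106&1.327\\
$Q$&1.931&2.113&2.276&2.437&2.714
\end{tabular}
\end{table}

All the estimates below are homogeneous in $(d(U,V),\ell,\ell')$. To shorten the formulas, we write them for the case in which each of these quantities that occurs is at most $1$.

\subsection{Comparison of the logarithmic derivatives}
Put $\Delta=N_U-N_V$, $\delta=g_U-g_V$ and $X=[-\lam,\lam\lam']$. We have
$$\Delta'=(S_U-S_V)+\tfrac12(N_U+N_V)\Delta.$$
Therefore $\Delta=\Delta(0)e+\tilde\Delta$, where $e(s)=\exp\int_0^s\frac12(N_U+N_V)$, and
\begin{equation}\label{Delta}
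\begin{aligned}
\tfrac34\le e\le1,&\qquad|\tilde\Delta(s)|\le\sigma_0s&&\text{for }s\ge0,\\
0<e\le k,&\qquad|\tilde\Delta(s)|\le\tfrac12k(\sigma_0+\sigma_1)|s|&&\text{for }s\le0.
\end{aligned}
\end{equation}
Here we used $\exp(-\int_0^1\omega)=(1+\Lam)^{-\bar\theta}\ge3/4$.

\begin{lem}\label{kernel}
We have $\delta(x)=-\int_x^1K(x,s)\Delta(s)\,ds$, where
$$0\le K(x,s)\le\hat g(x)\,\frac{1-s}{1-x},\qquad K(0,s)\ge\tfrac34(1-s).$$
\end{lem}
\begin{proof}
Let $\phi_U(s)=\int_x^sN_U$. Then $1/g_U(x)=\int_x^1\exp\phi_U$, and similarly for $V$. Let $M(s)$ be the logarithmic mean of $\exp\phi_U(s)$ and $\exp\phi_V(s)$. Subtracting the two identities gives the formula, with
$$K(x,s)=g_U(x)g_V(x)\int_s^1M.$$
The function $M$ is nonincreasing and is at most the arithmetic mean. Hence
$$K(x,s)\le\frac{1-s}{1-x}\,K(x,x)\le\frac{1-s}{1-x}\cdot\frac{g_U(x)+g_V(x)}2.$$
For $x=0$ we have $g_U,g_V\ge1$ and $M\ge3/4$.
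\end{proof}

Accordingly, write $\delta=-\Delta(0)\delta_0-\delta_1$, where $\delta_0=\int Ke\ge0$ and $\delta_1=\int K\tilde\Delta$. Consider the probability density $2(1-s)/(1-x)^2$ on $[x,1]$. For $x\ge0$ its mean is $(1+2x)/3$. For $x<0$, the conditional mean of $|s|$ is $1/3$ on $[0,1]$, and is at most $0.54\Lam$ on $[x,0]$. In each column $0.27k\Lam(\sigma_0+\sigma_1)\le B$. Since $(1-x)\hat g$ is decreasing, \eqref{Delta} gives
\begin{align}
\delta_0\le pk,\quad|\delta_1|\le pB,\quad|\delta|\le\tfrac12(1-x)\hat gA\le pA&\qquad\text{on }X,\label{dX}\\
\delta_0\le\tfrac12g_0,\quad|\delta_1|\le\tfrac16g_0\sigma_0(1+2x)&\qquad\text{on }[0,1).\label{dR}
\end{align}
Let $v=v_\lam$. Since $u(-\lam)=v(-\lam)=1$, we also have
\begin{equation}\label{uv}
|\log u(x)-\log v(x)|\le(x+\lam)\,pA/r\qquad\text{on }X.
\end{equation}

\subsection{The Schwarzian derivative}
Put $\eta(y)=y^2S_V(y)$. By Lemma~\ref{source}, $|y\eta'(y)|\le T_0$ on $[0,1]$. By \eqref{recS}, the difference $S_{\cR U}(x)-S^\lam(x)$ is $\lam^2$ times the value at $-\lam x\in X$ of
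$$S_U-S_V+(g_U^2-g_V^2)\Big(c+\frac{\eta(v)}{r^2}\Big)+\frac{g_U^2}{r^2}\Big(u^2(S_U-S_V)(u)+\eta(u)-\eta(v)\Big).$$
By \eqref{dX} and \eqref{uv}, the modulus of this function is at most $\cB(\sigma_0,\sigma_1)+q$, where
$$q(y)=\hat g(y)^2\big(\tfrac12(1-y)A+Z\big).$$
Apply $(*)$, and estimate $S^\lam-S^\mu$ by Lemma~\ref{source}. We obtain $|S_{\cR U}-S_{\cR V}|\le\cB(\tilde\sigma_0,\tilde\sigma_1)$ on $[-\lam',1]$, where
\begin{align*}
\tilde\sigma_0&=T_0+\Lam^2\max\big\{\sigma_0+g_0^2(\tfrac12A+Z),\ \sigma_1+g_-^2(\tfrac12(1+\Lam)A+Z)\big\},\\
\tilde\sigma_1&=T_1+\Lam^2\big(\sigma_0+g_+^2(\tfrac12(1-\Lam^2)A+Z)\big).
\end{align*}
By Table~\ref{t2}, $\tilde\sigma_i\le\gamma\sigma_i$.

\subsection{The nonlinearity at the origin}
In this subsection $u,v,g_U$ are evaluated at $0$. Put $\vartheta=\theta-\xi(v)/r\in[\theta,3/4]$. By \eqref{recN},
$$N_{\cR U}(0)-N^\lam(0)=-\lam\Big[\Delta(0)+\vartheta\,\delta(0)-\frac{g_U}r\big(u\Delta(u)+\xi(u)-\xi(v)\big)\Big].$$
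From $u^r=\exp(-\int_{-\lam}^0g_U)$ and admissibility, we get $u\ge3/4$ and $u^2\le5/6$.

Substitute $\Delta=\Delta(0)e+\tilde\Delta$. The coefficient of $\Delta(0)$ in the bracket is $1-\beta$, where
$$\beta=\vartheta\,\delta_0(0)+\frac{ug_U}r\,e(u).$$
By Lemma~\ref{kernel} and \eqref{Delta},
$$\frac38\le\frac9{16}\Big(\frac\theta2+\frac1r\Big)\le\beta\le\frac78\,g_0<1.04.$$
Thus $|1-\beta|\le5/8$. The terms containing $\tilde\Delta$ contribute at most $g_0\sigma_0(\frac18+\frac5{6r})$. By \eqref{xi} and \eqref{uv}, $|\xi(u)-\xi(v)|\le0.6\Lam pA/r$.

Adding the bound for $N^\lam(0)-N^\mu(0)$ from Lemma~\ref{source}, we find that $|N_{\cR U}(0)-N_{\cR V}(0)|$ is at most
$$\tilde\nu=\Lam\Big[\frac58\nu+g_0\sigma_0\Big(\frac18+\frac5{6r_1}\Big)+\bar\theta+\frac{0.6\,\Lam g_0(pA+g_-)}{r_1^2}\Big].$$
By Table~\ref{t2}, $\tilde\nu\le\gamma\nu$. This proves the first inequality of Theorem~\ref{contr}.

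\subsection{The scaling factor}
For $W=U$ or $W=V$, put
$$w(W,t,t')=\int_{-t}^{tt'}g_W,\qquad H(W,t,t')=\log\frac{W(\exp(-w/r))}{W(-t)}.$$
We use these with $(t,t')=(\lam,\lam')$ for $U$, and with any $t,t'\in[\ul,\Lam]$ for $V$. Equations \eqref{scal} say that
\begin{equation}\label{H}
r\log\lam=H(U,\lam,\lam'),\qquad r\log\mu=H(V,\mu,\mu').
\end{equation}
In all cases $w_0\le w\le w_+$, where
$$w_0=\log\frac{1+t}{1-tt'}\ge\log\frac1{1-\ul},\qquad w_+=\int_{-\Lam}^{\Lam^2}\hat g.$$
In the five columns $w_+$ is at most $0.69$, $0.75$, $0.81$, $0.86$, $0.92$.

For $w\in[w_0,w_+]$ let $y=\exp(-w/r)$ and $\kappa=yg_V(y)/r$. We have
$$0\le yg_V(y)-\frac y{1-y}\le\frac{\omega(1)}2<0.116,\qquad 0\le\frac y{1-y}-\frac rw+\frac12\le\frac w{12r}.$$
It follows that
\begin{equation}\label{kappa}
0.9\le\kappa\le\frac1w-\frac19.
\end{equation}
Jensen's inequality gives $t(1+t')/w_0\le1+t(1-t')/2$. Consequently,
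\begin{equation}\label{jensen}
t(1+t')\Big(\frac1{w_0}-\frac19\Big)\le1+\frac{t(7-11t')}{18}\le1.1,\qquad(\kappa-1)\,t(1+t')\le L_2.
\end{equation}

\emph{Changing the function.} Take $(t,t')=(\lam,\lam')$. By the mean value theorem, there is an intermediate value of $w$ for which
$$H(U,\lam,\lam')-H(V,\lam,\lam')=-\int_{\lam\lam'}^b\delta+(\kappa-1)\int_X\delta.$$
Here $[\lam\lam',b]\subset[\ul^2,\bar b]$. If $\kappa\ge1$, the two contributions of $\delta_0$ have opposite signs. If $\kappa<1$, then $(1-\kappa)|X|\le0.082<L_2$. So by \eqref{dX}, \eqref{dR} and \eqref{jensen}, the modulus of the difference is at most
$$Q_1=\nu\max\big\{\tfrac12g_0L_1+0.082\,pk,\ pkL_2\big\}+\tfrac16g_0\sigma_0L_1(1+\bar b+\ul^2)+pBL_2.$$

\emph{Changing the scaling factors.} For $W=V$,
$$t'\partial_{t'}H=\kappa\,tt'g_V(tt'),\qquad t\,\partial_tH=\kappa\,tt'g_V(tt')+(\kappa-1)\,t\,g_V(-t).$$
Both are positive, since $\kappa\ge0.9$, $t'\ge0.34$ and $g_V(-t)\le1\le g_V(tt')$.

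The function $(1-x)g_V=1-(1-x)G_V$ is nonincreasing, so $w\ge(1-tt')g_V(tt')\,w_0$. By \eqref{kappa} and \eqref{jensen},
$$\kappa\,tt'g_V(tt')\le\frac{tt'}{1-tt'}\Big(\frac1{w_0}-\frac19\Big)\le\frac{1.1\,\Lam}{(1+\Lam)(1-\Lam^2)}.$$
Hence the sum of the two logarithmic partial derivatives is at most
$$Q_2=\frac{2.2\,\Lam}{(1+\Lam)(1-\Lam^2)}+\frac{L_2}{1+\ul}.$$

Put $Q=Q_1+Q_2$. By \eqref{H},
$$r\ell\le Q\max\{d(U,V),\ell,\ell'\}.$$
By Table~\ref{t2}, $Q\le\gamma r_1$. As $\gamma<1$, the term $\ell$ can be removed from the maximum. This completes the proof of Theorem~\ref{contr}. \qed

\section{Proof of Theorem \ref{main1}}

\subsection{Uniqueness of the Epstein orbit}
Let $(U_n)$ and $(V_n)$ be two Epstein orbits, with scaling factors $\lam_n$ and $\mu_n$. By Proposition~\ref{class}, every $U_n$ is admissible, and
$$D=\sup_{n\in\mathbb Z}\max\{d(U_n,V_n),\ |\log(\lam_n/\mu_n)|\}$$
is finite. Theorem~\ref{contr} gives $D\le\gamma D$, so $D=0$. Thus $U_n$ and $V_n$ have the same nonlinearity and the same normalization, and they coincide.

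Infinitely renormalizable maps of exponent $r$ exist \cite{Ep}, so Theorem~\ref{real} provides an Epstein orbit. This orbit equals its own shift. It is therefore a fixed point $f_*$, with $F_*$ analytic. This proves (2).

\subsection{Convergence of smooth maps}
Let $f$ be infinitely renormalizable. By Theorem~\ref{real} and (2), $F_n\to F_*$ in $C^1$. Hence $\lam_n\to\lam_*$, and $U_n-U_*\to0$ in $C^1[-\lam_n,1]$.

Let $s_n$ be the supremum of $|S_n-S_*|$ on $[-\lam_n,1]$. Formula \eqref{recS} gives
$$s_{n+1}\le\big(\Lam^2(1+g_+^2/r^2)+o(1)\big)s_n+o(1).$$
The constant is less than $1/2$, so $s_n\to0$. The functions $\chi_n=|U_n'|^{-1/2}$ satisfy $\chi_n''=-S_n\chi_n/2$. Since $\chi_n$ and $\chi_n''$ converge uniformly, so does $\chi_n'$. Therefore $N_n-N_*$ and $G_n-G_*$ tend to $0$ uniformly.

By Proposition~\ref{class}, $U_*$ satisfies the conditions of admissibility with strict inequalities. So $U_n$ is admissible for all large $n$. For such $n$ put
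$$D_n=\sup_{m\ge n}d(U_m,U_*),\qquad\ell_n=|\log(\lam_n/\lam_*)|.$$
The second inequality of Theorem~\ref{contr} gives $\sup_{m\ge n}\ell_m\le\gamma D_n$. The first then gives $D_{n+1}\le\gamma D_n$.

Thus $D_n$ and $\ell_n$ are $O(\gamma^n)$. By \eqref{Delta}, so is the $C^1$ norm of $N_n-N_*$. Integrating twice and passing to the inverse functions, we obtain (3). Statement (1) follows from (3). \qed

\section{Rigidity of the attractor}

\begin{proof}[Proof of Theorem \ref{main2}]
It suffices to compare $f$ with $f_*$. The attractors $\Omega_n$ of $f_n=\cR^nf$ satisfy
$$\Omega_n=\psi_{n,0}(\Omega_{n+1})\sqcup\psi_{n,1}(\Omega_{n+1}),\qquad\psi_{n,0}(x)=-\lam_nx,\quad\psi_{n,1}(x)=u_n(-\lam_nx).$$
The conjugacies $h_n:\Omega_n\to\Omega_*$ are increasing, and $h_n\circ\psi_{n,i}=\psi_{*,i}\circ h_{n+1}$.

The branches are $C^3$ diffeomorphisms, so we may discard finitely many levels and assume that every $U_n$ is admissible. Then $1/50\le|\psi_{n,i}'|\le\gamma$. By Theorem~\ref{main1}, $\psi_{n,i}-\psi_{*,i}=O(\gamma^n)$ in $C^2$. It follows that $h_n-\mathrm{id}=O(\gamma^n)$.

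For $x\in\Omega_0$, define $x_n\in\Omega_n$ and $i_n\in\{0,1\}$ by $x_0=x$ and $x_n=\psi_{n,i_n}(x_{n+1})$. Let $y\ne x$ be another point of $\Omega_0$, and let $m$ be the first index at which the two itineraries differ. Then $|x_m-y_m|$ is bounded below, and $|x-y|\ge\mathrm{const}\cdot50^{-m}$. Denoting divided differences by square brackets, we have
$$h_0[x,y]=h_m[x_m,y_m]\prod_{n<m}a_n(x,y),\qquad a_n(x,y)=\frac{\psi_{*,i_n}[h_{n+1}(x_{n+1}),h_{n+1}(y_{n+1})]}{\psi_{n,i_n}[x_{n+1},y_{n+1}]}.$$

Here $h_m[x_m,y_m]=1+O(\gamma^m)$. Both $a_n(x,y)$ and its diagonal value $a_n(x,x)$ are $1+O(\gamma^n)$, and they differ by $O(\gamma^{m-n})$. Hence the product $J(x)=\prod_{n\ge0}a_n(x,x)$ converges and is bounded away from $0$, and
$$h_0[x,y]=J(x)+O(\gamma^{m/2})=J(x)+O(|x-y|^\alpha),\qquad\alpha=\frac{\log(1/\gamma)}{2\log50}.$$
Exchanging $x$ and $y$ shows that $J$ is $\alpha$-H\"older.

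By Whitney's theorem, $h_0$ has a $C^{1+\alpha}$ extension whose derivative on $\Omega_0$ is $J$. This derivative is positive near $\Omega_0$. Since $h_0$ is increasing, a modification on finitely many complementary intervals makes the extension a diffeomorphism of $\mathbb R$.
\end{proof}

\end{document}
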